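\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\codim}{codim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Almost commuting matrices in the rank metric:\\
stability for pairs and failure for triples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of Elek and Grabowski shows that unitary or self-adjoint matrices whose commutators have small normalized rank are close, in normalized rank, to commuting matrices. We settle the corresponding problem for arbitrary matrices over an arbitrary field. Two $n\times n$ matrices whose commutator has rank $\delta n$ can be made to commute by perturbations of rank $O(\delta^{1/4}\log(2/\delta)\,n)$, and invertibility can be preserved. By contrast, there are triples whose commutators have rank at most $2\sqrt n$ and which cannot be made to commute by perturbations of rank $o(n)$. Thus $\F[x_1,\ldots,x_d]$ and $\mathbb Z^d$ are rank-stable if and only if $d\le 2$. The proof for pairs rests on a low-rank perturbation which makes a truncated moment matrix recursively determinate, in the manner of Curto and Fialkow, and leaves the commutator unchanged.
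\end{abstract}

\section{Introduction}\label{Intro}

Let $\F$ be a field, let $V$ be an $\F$-vector space of finite dimension $n$, and let $X_1,\ldots,X_d$ be operators on $V$. The \emph{rank stability problem} for commutativity asks whether for each $\varepsilon>0$ there is a $\delta>0$, independent of $n$, such that
\begin{equation}\label{almost}
\rank(X_iX_k-X_kX_i)\le\delta n\qquad(1\le i,k\le d)
\end{equation}
implies the existence of commuting operators $X_1',\ldots,X_d'$ on $V$ with
\begin{equation}\label{near}
\rank(X_i-X_i')\le\varepsilon n\qquad(1\le i\le d).
\end{equation}
When this holds, the algebra $\F[x_1,\ldots,x_d]$ is called \emph{rank-stable}. The same statement with all $X_i$ and $X_i'$ invertible is rank stability of the group $\mathbb Z^d$ over $\F$.

The analogous questions for other metrics have a long history. In the operator norm, almost commuting pairs of self-adjoint contractions are near commuting pairs \cite{Lin}, while this fails for self-adjoint triples \cite{Da} and for general pairs \cite{Ch}. Almost commuting permutations are near commuting permutations in the Hamming metric \cite{AP}, with a polynomial rate \cite{BM}. For the rank metric the question goes back at least to \cite{GR}. The closest earlier result is that of G.~Elek and \L.~Grabowski \cite{EG}, who proved that (\ref{almost}) implies (\ref{near}), for every $d$, when $\F=\mathbb C$ and each $X_i$ is unitary or self-adjoint. The problem for unrestricted matrices is left open in \cite{EG} and in the general study of rank stability in \cite{BBG}. To our knowledge it has remained open even for two complex matrices.

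Our main results are Theorems \ref{pairs} and \ref{triples}. Theorem \ref{pairs} gives an affirmative answer for $d=2$, over every field and with a polynomial rate. Theorem \ref{triples} gives a negative answer for $d=3$, again over every field, so the hypothesis in \cite{EG} cannot be dropped. Together they decide the problem for all $d$ (Corollary \ref{dichotomy}). The exponent $1/4$ in our rate cannot be raised above $1/2$ (Example \ref{slit}); we do not determine its optimal value.

The method for pairs comes from the truncated moment problem. R.~Curto and L.~Fialkow \cite{CF} study bivariate moment matrices that are \emph{recursively determinate}: there are two column relations, one for each variable. If these generate all of the column relations, then they can be propagated consistently. The band of undetermined columns shrinks at each step, and what remains is a flat moment matrix whose columns are spanned by a rectangular grid of monomials. On such a column space, multiplication by $x$ and multiplication by $y$ commute.

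Now a pair $X,Y$, a vector $v$ and a functional $\lambda$ give rise to moments $\lambda(X^aY^bv)$. Suppose that, up to some large degree, all relations among the vectors $X^aY^bv$ are generated by one polynomial $P$. In Theorem \ref{flat} we choose $\lambda$ so that the moments obey a second recursion $q(x)=0$, and we then force $v$ to obey this recursion by a perturbation of rank at most $\deg P$ in each operator. This closes off a grid of monomials on which the operators commute. The essential point is that \emph{the commutator does not change}, so the step can be repeated without any accumulation of error. When no such $v$ remains, Theorem \ref{rest} covers the noncommutative part of the pair by square grids. Covering by arrays of monomials is also the approach of \cite{EG}; here it is preceded by the first step, which deals with relations $P$ having repeated factors. Positivity plays no role, and the proof for pairs is self-contained.

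We conclude this section by illustrating the basic perturbation for a parabola. It is a form of state feedback; for related uses of divided differences with commuting operators, see \cite{LKMV}.

\begin{example}\label{parabola}
Let $P=y-x^2$ and $q=x^L$, with $L\ge2$. Suppose that $v\in V$ and $\lambda\in V^*$ satisfy $\lambda Y=\lambda X^2$ and
\[
YX^iv=X^{i+2}v,\qquad \lambda(X^iv)=\delta_{i,L-1}\qquad(0\le i\le L).
\]
Let $E$ be the operator $u\mapsto\lambda(u)X^Lv$, and set
\[
X_1:=X-E,\qquad Y_1:=Y-XE-EX .
\]
We have $E^2=0$, $YE=X^2E$ and $EY=EX^2$, from which $X_1Y_1-Y_1X_1=XY-YX$. The span of $v,Xv,\ldots,X^{L-1}v$ is invariant under $X_1$ and $Y_1$, and on it these operators act as multiplication by $x$ and $y$ on $\F[x,y]/(y-x^2,x^L)$. \qed
\end{example}

\section{The correction of an almost commuting pair}\label{Sect2}

Let $X,Y$ be operators on $V$, and write $\Gamma:=[X,Y]=XY-YX$. By a \emph{correction} of $(X,Y)$ we mean a commuting pair $(X',Y')$ on $V$; if $X$ and $Y$ are both invertible, we require $X'$ and $Y'$ to be invertible as well. Set
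\[
\Delta(X,Y):=\min\{\rank(X-X')+\rank(Y-Y'):\ (X',Y')\text{ is a correction of }(X,Y)\}.
\]
Let $\cP:=\F[x,y]$, and let $\cP_k$ denote the polynomials of degree at most $k$. For $g=\sum g_{ab}x^ay^b$ we put $g(X,Y):=\sum g_{ab}X^aY^b$. With $\mathbf w$ ranging over the words in $X,Y$ of length at most $k$, define
\[
R_k:=\sum_{\mathbf w}\Ran(\mathbf w\Gamma),\qquad
K_k:=\bigcap_{\mathbf w}\ker(\Gamma\mathbf w),\qquad
R:=\bigcup_kR_k ,
\]
where $R_k:=0$ for $k<0$. The subspace $R$ is invariant under $X$ and $Y$, and the induced operators on $V/R$ commute.

\begin{lemma}\label{reorder}
Suppose $\rank\Gamma\le r$.
\begin{enumerate}
\item[(i)] If two noncommutative polynomials of degree at most $k$ have the same image in $\cP$, then the difference of their values at $(X,Y)$ has range in $R_{k-2}$ and vanishes on $K_k$.
\item[(ii)] $R_k=\sum_{a+b\le k}\Ran(X^aY^b\Gamma)$. Both $\dim R_k$ and $\codim K_k$ are at most $r\binom{k+2}{2}$.
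\end{enumerate}
\end{lemma}

\begin{proof}
Interchanging two adjacent letters in a word of length at most $k$ changes its value by $0$ or by $\pm\mathbf w_1\Gamma\mathbf w_2$, where the lengths of $\mathbf w_1$ and $\mathbf w_2$ sum to at most $k-2$. This proves (i). The formula for $R_k$ follows by induction on $k$, and it bounds $\dim R_k$. The bound for $K_k$ follows by transposition.
\end{proof}

Fix an integer $j\ge1$ and put $D:=6j$. For $P\in\cP$ with $1\le\deg P\le j$, we say that $v\in V$ is a \emph{$P$-vector} if
\begin{equation}\label{Pv1}
v\in K_D,\qquad P(X,Y)v=0,
\end{equation}
and
\begin{equation}\label{Pv2}
g\in\cP_D,\quad g(X,Y)v\in\Ran P(X,Y)+R_D\quad\Longrightarrow\quad P\mid g .
\end{equation}
By (\ref{Pv1}) and Lemma \ref{reorder}, every multiple of $P$ in $\cP_D$ annihilates $v$. Condition (\ref{Pv2}) says that there are no further relations, even modulo $\Ran P(X,Y)+R_D$. Lemma \ref{reorder} also shows that neither condition depends on our convention of writing $X$ to the left of $Y$.

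The main step is the following result, which we prove in Section \ref{PROOF}.

\begin{theorem}\label{flat}
Suppose $(X,Y)$ has a $P$-vector, where $m:=\deg P$ satisfies $1\le m\le j$. Then there is a pair $(\bar X,\bar Y)$ on a space $\bar V$ such that
\[
\dim\bar V\le\dim V-mj,\qquad \rank[\bar X,\bar Y]\le\rank[X,Y],\qquad
\Delta(X,Y)\le\Delta(\bar X,\bar Y)+4m .
\]
\end{theorem}

The complementary case is treated in Section \ref{PROOF2}.

\begin{theorem}\label{rest}
There is an absolute constant $C_0$ with the following property. Suppose $\dim V\le n$ and $\rank[X,Y]\le r$, where $r\ge1$ and $rj^4\le n$. If $(X,Y)$ has no $P$-vector for any $P$ with $1\le\deg P\le j$, then
\[
\Delta(X,Y)\le C_0\,\frac nj\,\log(2j).
\]
\end{theorem}

Combining these theorems, we obtain our first main result.

\begin{theorem}\label{pairs}
There is an absolute constant $C$ with the following property. Let $X,Y$ be $n\times n$ matrices over a field $\F$, with $\rank(XY-YX)\le r$, where $1\le r\le n$. Then there are commuting $n\times n$ matrices $X',Y'$ over $\F$ such that
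\[
\rank(X-X')+\rank(Y-Y')\le C\,r^{1/4}n^{3/4}\log(2n/r).
\]
If $X$ and $Y$ are invertible, then $X'$ and $Y'$ may be taken invertible.
\end{theorem}

\begin{proof}
Let $j:=\lfloor(n/r)^{1/4}\rfloor$, and apply Theorem \ref{flat} repeatedly for as long as its hypothesis holds. The rank of the commutator stays at most $r$. Each step lowers the dimension, and its cost $4m$ is at most $4/j$ times the drop in dimension. The process therefore stops, at a total cost of at most $4n/j$, and the last pair satisfies the hypotheses of Theorem \ref{rest}. Thus $\Delta(X,Y)\le(4+C_0\log(2j))\,n/j$. Since $\frac12(n/r)^{1/4}\le j\le n/r$, the result follows.
\end{proof}

The next example shows that $\Delta(X,Y)$ cannot be bounded in terms of $r$ alone. A similar obstruction for permutations appears in \cite{BM}.

\begin{example}\label{slit}
Take a basis $e_{ab}$ $(0\le a,b<2t)$, with $e_{ab}:=0$ outside this range. Let $Xe_{ab}:=e_{a+1,b}$ and $Ye_{ab}:=e_{a,b+1}$, except that $Ye_{a,t-1}:=0$ for $a\ge t$. The commutator vanishes on each basis vector other than $e_{t-1,t-1}$, so it has rank one. For $a,b<t$ we have $X^tY^te_{ab}=e_{a+t,b+t}$ and $Y^tX^te_{ab}=0$.

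Now pass to the direct sum of $r$ copies. Then $n=4rt^2$, $\rank[X,Y]=r$ and $\rank[X^t,Y^t]\ge rt^2$. Since $\rank(X^t-X'^t)\le t\rank(X-X')$, and likewise for $Y$, we have $\rank[X^t,Y^t]\le2t\,\Delta(X,Y)$. Hence $\Delta(X,Y)\ge rt/2=\frac14\sqrt{rn}$. \qed
\end{example}

For three matrices there is no estimate at all. We prove this in Section \ref{Sect3}.

\begin{theorem}\label{triples}
There is an absolute constant $\varepsilon_0>0$ such that, for infinitely many $n$, there are nilpotent $n\times n$ matrices $X,Y,Z$ with entries in $\{0,1\}$ having the following properties over every field:
\begin{enumerate}
\item[(i)] $[Y,Z]=0$, $\rank[X,Y]\le2\sqrt n$ and $\rank[X,Z]\le2\sqrt n$;
\item[(ii)] every commuting triple $X',Y',Z'$ of $n\times n$ matrices satisfies
\[
\rank(X-X')+\rank(Y-Y')+\rank(Z-Z')\ge\varepsilon_0n .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{dichotomy}
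Let $\F$ be any field. The algebra $\F[x_1,\ldots,x_d]$ is rank-stable if and only if $d\le2$. The same holds for the group $\mathbb Z^d$ over $\F$.
\end{corollary}

\begin{proof}
The case $d=1$ is trivial, and the case $d=2$ follows from Theorem \ref{pairs}. For $d\ge3$, Theorem \ref{triples} shows that the invertible matrices $I+X,I+Y,I+Z,I,\ldots,I$ give a counterexample to both statements.
\end{proof}

\section{A triple that cannot be corrected}\label{Sect3}

In this section we prove Theorem \ref{triples}. We first construct operators $M_1,\ldots,M_k$, with $k$ fixed, such that every operator which almost commutes with them has either very small or almost full rank. A nilpotent shift $J$ with small kernel will nevertheless almost commute with all of them. This could not happen with exact commutation, since some power of $J$ has intermediate rank. We then encode $M_1,\ldots,M_k$ in two commuting nilpotent operators, in the spirit of Gelfand and Ponomarev \cite{GP}. Expansion was used earlier by Ioana \cite{Io} to obstruct the permutation stability of product groups.

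We need one deep result, the existence of monotone expanders. Write $[m]:=\{1,\ldots,m\}$.

\begin{theorem}[Bourgain and Yehudayoff \cite{BY}]\label{BYthm}
There are absolute constants $c>0$ and $k_0$ such that, for every sufficiently large $m$, there are strictly increasing partial maps $\psi_1,\ldots,\psi_{k_0}$ from $[m]$ to $[m]$ satisfying $|\bigcup_i\psi_i(A)|\ge(1+c)|A|$ whenever $A\subseteq[m]$ and $|A|\le m/2$.
\end{theorem}

Adjoin the inverse maps to this list, and apply the theorem to $A$ or to its complement. We obtain
\begin{equation}\label{expand}
\sum_{i=1}^{2k_0}|\psi_i(A)\setminus A|\ge c\min(|A|,m-|A|)\qquad(A\subseteq[m]).
\end{equation}
Order the grid $\Omega:=[m]\times[m]$ lexicographically, and let $k:=2k_0+2$. Define partial maps of $\Omega$, wherever the right-hand sides are defined and lie in $\Omega$, by
\[
\phi_i(a,b):=(\psi_i(a),b)\quad(i\le 2k_0),\qquad
\phi_{k-1}(a,b):=(a,b+a),\qquad \phi_k(a,b):=(a,b-a).
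\]
Each $\phi_i$ is strictly increasing. Let $M_i$ be the operator on $\F^\Omega$ which sends the basis vector $e_z$ to $e_{\phi_i(z)}$, or to $0$ if $\phi_i(z)$ is undefined.

\begin{lemma}\label{zeroone}
With $c_1:=2+9/c$, every operator $E$ on $\F^\Omega$ satisfies
\[
\min(\rank E,\ m^2-\rank E)\le c_1\sum_{i=1}^k\rank[E,M_i].
\]
\end{lemma}

\begin{proof}
We use the leading-term argument of Dvir and Shpilka (\cite{DS}; cf.\ \cite{DW}). The leading position of a nonzero vector is the largest element of its support. Let $A\subseteq\Omega$ be the set of leading positions of nonzero vectors in $U:=\Ran E$, so that $|A|=\rank E$. If $u$ has leading position $z$ and $\phi_i(z)$ is defined, then $M_iu$ has leading position $\phi_i(z)$. Hence
\[
|\phi_i(A)\setminus A|\le\dim(U+M_iU)-\dim U\le\rank[E,M_i].
\]
It thus suffices to prove that $\min(|A|,m^2-|A|)\le c_1\partial$, where $\partial:=\sum_i|\phi_i(A)\setminus A|$.

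Let $B$ be the set of those $b$ for which $(a,b)\in A$ for more than $m/2$ values of $a$. Put $A':=[m]\times B$, and let $s$ be the size of the symmetric difference of $A$ and $A'$. Applying (\ref{expand}) for each fixed $b$ gives $s\le\partial/c$. Each pair $b\in B$, $b'\in[m]\setminus B$ determines $a=|b-b'|\in[m]$, so
\[
|B|(m-|B|)=|\phi_{k-1}(A')\setminus A'|+|\phi_k(A')\setminus A'|\le\partial+4s .
\]
Therefore $\min(|A|,m^2-|A|)\le s+m\min(|B|,m-|B|)\le s+2|B|(m-|B|)\le2\partial+9s\le c_1\partial$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triples}]
Define $J$ on $\F^\Omega$ by $Je_{(a,b)}:=e_{(a,b+1)}$ for $b<m$, and $Je_{(a,m)}:=0$. Then $J$ commutes with $M_1,\ldots,M_{k-1}$. The operator $[J,M_k]$ vanishes on $e_{(a,b)}$ unless $b\in\{a,m\}$, so its rank is at most $2m$.

Let $V$ be the direct sum of $\nu:=\binom{k+1}2+1$ copies of $\F^\Omega$, indexed by a symbol $*$ and by the pairs $(s,t)$ with $s,t\ge0$ and $s+t<k$. Thus $n=\nu m^2$. For $u\in\F^\Omega$, write $u_*$ and $u_{s,t}$ for its copies in $V$. Let $X$ act as $J$ on every summand. With $M_0:=I$, define $Yu_*:=Zu_*:=0$ and
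\[
\begin{array}{lll}
Yu_{s,t}:=u_{s+1,t},&\quad Zu_{s,t}:=u_{s,t+1}&\quad(s+t<k-1),\\[2pt]
Yu_{s,t}:=(M_{s+1}u)_*,&\quad Zu_{s,t}:=(M_su)_*&\quad(s+t=k-1).
\end{array}
\]
These three operators are nilpotent, and $YZ=ZY$. Since $M_k$ occurs in at most one block of each of $Y$ and $Z$, (i) holds.

Let $\iota_0,\iota_*$ be the inclusions of the summands indexed by $(0,0)$ and $*$, and let $\pi_0,\pi_*$ be the corresponding projections. Then
\begin{equation}\label{encode}
Y^iZ^{k-i}=\iota_*M_i\pi_0\qquad(0\le i\le k).
\end{equation}
To prove (ii) we may assume that $\F$ is algebraically closed. Let $X',Y',Z'$ commute, and let $\rho$ be the sum of the three ranks in (ii). Put $G_i:=Y'^iZ'^{k-i}$. By (\ref{encode}), $\rank(G_i-\iota_*M_i\pi_0)\le k\rho$. If $E$ is any polynomial in $X'$, then $E$ commutes with $G_i$, whence
\begin{equation}\label{Ecomm}
\rank(E\iota_*M_i\pi_0-\iota_*M_i\pi_0E)\le2k\rho\qquad(0\le i\le k).
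\end{equation}
Set $E_0:=\pi_0E\iota_0$ and $E_*:=\pi_*E\iota_*$. Multiplying the operator in (\ref{Ecomm}) by $\pi_*$ on the left and by $\iota_0$ on the right gives $\rank(E_*M_i-M_iE_0)\le2k\rho$. The case $i=0$ reads $\rank(E_*-E_0)\le2k\rho$, so $\rank[E_0,M_i]\le4k\rho$ for every $i$. By Lemma \ref{zeroone}, $\rank E_0$ lies within $4c_1k^2\rho$ of $0$ or of $m^2$.

The case $i=0$ of (\ref{Ecomm}) also gives $\rank(E\iota_*-\iota_*E_0)\le2k\rho$, while $\rank(EG_0)$ lies within $k\rho$ of $\rank(E\iota_*\pi_0)=\rank(E\iota_*)$. With $c_2:=4c_1k^2+3k$, we conclude that
\begin{equation}\label{gap}
\rank(EG_0)\le c_2\rho\quad\text{or}\quad\rank(EG_0)\ge m^2-c_2\rho .
\end{equation}

Let $z_1,\ldots,z_n$ be the eigenvalues of $X'$, with multiplicity, and let $r_t$ be the rank of $(X'-z_t)\cdots(X'-z_1)G_0$. Then $r_0\ge m^2-c_2\rho$, and $r_n=0$ by the Cayley--Hamilton theorem. Moreover,
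\[
r_{t-1}-r_t\le\dim\ker(X'-z_t)\le\dim\ker(X-z_t)+\rho\le\nu m+\rho .
\]
Each $r_t$ satisfies (\ref{gap}), so $m^2-2c_2\rho\le\nu m+\rho$. For $m\ge2\nu$ this yields $\rho\ge\varepsilon_0n$, with $\varepsilon_0:=1/(2\nu(2c_2+1))$.
\end{proof}

\section{Proof of Theorem \ref{flat}}\label{PROOF}

The proof has two steps: (i) a perturbation which preserves the commutator and produces an invariant subspace spanned by a grid of monomials; and (ii) the separation of this subspace from the rest of $V$. We begin by choosing the second recursion and the moments.

Let $v$ be a $P$-vector. Interchanging the variables if necessary, we may assume that $w:=\deg_yP\ge m/2$. Let $a(x)$ be the coefficient of $y^w$ in $P$. If $X$ and $Y$ are both invertible, put $\theta:=xy$ and $f:=x\,a(x)P(x,0)$; otherwise put $\theta:=1$ and $f:=a(x)$. In the first case $P(x,0)\neq0$, since $P=yg$ would imply $g(X,Y)v=0$, contrary to (\ref{Pv2}). Thus in both cases $f\ne0$ and $\deg f\le2m\le L:=2j$. Let $q(x)$ be the monic scalar multiple of $1+x^{L-\deg f}f$. It has degree $L$ and is coprime to $f$.

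Since $a$ is a unit modulo $q$, the space
\[
W:=\operatorname{span}\{x^sy^t:\ 0\le s<L,\ 0\le t<w\}
\]
maps isomorphically onto $T:=\cP/(P,q)$, and $\dim T=Lw\ge mj$. By the choice of $f$, $\theta$ is a unit in $T$.

We use a second pair of variables $\xi,\eta$, and we write $\hat g:=g(\xi,\eta)$ for $g\in\cP$. The linear maps $\sigma$, $\tau$, $\ell$ and $\lambda_u$ introduced below act on the variables $\xi,\eta$ and treat $x,y$ as parameters. Let $\Lambda:=\F[\xi]/(\hat q)$, so that $\Lambda[\eta]/(\hat P)$ is a copy of $T$, free over $\Lambda$ with basis $1,\ldots,\eta^{w-1}$. Let $\sigma:\Lambda[\eta]/(\hat P)\to\Lambda$ be $\hat a^{-1}$ times the coefficient of $\eta^{w-1}$. Let $\tau:\Lambda\to\F$ be the coefficient of $\xi^{L-1}$ with respect to the basis $1,\ldots,\xi^{L-1}$. Our moment functional is $\ell:=\tau\circ\sigma$; viewed on $\F[\xi,\eta]$, it vanishes on the ideal $(\hat P,\hat q)$. Finally, introduce the divided differences
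\[
Q:=\frac{q(x)-q(\xi)}{x-\xi},\qquad
P_1:=\frac{P(x,y)-P(\xi,y)}{x-\xi},\qquad
P_2:=\frac{P(\xi,y)-P(\xi,\eta)}{y-\eta},
\]
which satisfy
\begin{equation}\label{telescope}
(x-\xi)P_1+(y-\eta)P_2=P-\hat P .
\end{equation}

\begin{lemma}\label{model}
For every $g\in W$,
\begin{enumerate}
\item[(a)] $\ell(QP_2\hat g)=g$;
\item[(b)] $xg-q\,\ell(P_2\hat g)\in W$;
\item[(c)] $yg+q\,\ell(P_1\hat g)\in W+P\cP_{L-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e\in\F[x]$ have degree less than $L$, and let $e_t$ be the remainder of $x^te$ modulo $q$. Then $xe_t=e_{t+1}+\tau(\xi^t\hat e)q$, so $x^ie=e_i+q\sum_{t<i}x^{i-1-t}\tau(\xi^t\hat e)$. By linearity, for $h\in\F[x]$,
\begin{equation}\label{quotient}
\tau\Big(\frac{h(x)-h(\xi)}{x-\xi}\,e(\xi)\Big)\ \text{ is the quotient of $he$ on division by $q$.}
\end{equation}
This remains true when $h$ and $e$ have coefficients in $\F[y]$.

Modulo $\hat P$ we have $(y-\eta)P_2=P(\xi,y)$, so $P_2\cdot(g(\xi,y)-\hat g)$ is a multiple of $P(\xi,y)$. Since $\sigma(P_2)=1$, it follows that $g(\xi,y)-\sigma(P_2\hat g)$ is a multiple of $P(\xi,y)$ in $\Lambda[y]$. It has degree less than $w$ in $y$, and the leading coefficient of $P(\xi,y)$ is a unit. Hence
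\begin{equation}\label{interp}
\sigma(P_2\hat g)=g(\xi,y).
\end{equation}

Part (a) follows from (\ref{interp}) and from (\ref{quotient}) with $h=q$. By (\ref{interp}), $\ell(P_2\hat g)$ is the coefficient of $x^{L-1}$ in $g$, which proves (b). For (c), let $e\in\F[x]$ be the polynomial of degree less than $L$ that represents $\sigma(\hat g)$. Since $P_1$ does not involve $\eta$, we have $\ell(P_1\hat g)=\tau(P_1\hat e)$. So (\ref{quotient}) gives $Pe=q\,\ell(P_1\hat g)+g_1$, where $\deg_xg_1<L$ and $\deg_yg_1\le w$. The coefficient of $y^w$ in $g_1$ is the remainder of $ae$ modulo $q$, which is the coefficient of $y^{w-1}$ in $g$. Thus $yg-g_1\in W$, and (c) follows.
\end{proof}

We now realize these moments in $V$. By (\ref{Pv1}) and (\ref{Pv2}), the map $g\mapsto g(X,Y)v$ embeds $\cP_D/(\cP_D\cap P\cP)$ in $V/(\Ran P(X,Y)+R_D)$. Hence there is a $\lambda\in V^*$ which vanishes on $\Ran P(X,Y)+R_D$ and satisfies
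\begin{equation}\label{moments}
\lambda(g(X,Y)v)=\ell(\hat\theta^{-1}\hat g)\qquad(g\in\cP_D).
\end{equation}
Define
\[
\alpha(g):=(\theta g)(X,Y)v\quad(g\in\cP_{D-2}),\qquad
\lambda_u(\hat g):=\lambda(g(X,Y)u)\quad(g\in\cP_D,\ u\in V).
\]
By Lemma \ref{reorder} and (\ref{moments}), the following rules hold whenever each of the products displayed has degree at most $D-2$:
\begin{gather}
X\alpha(g)=\alpha(xg),\qquad Y\alpha(g)=\alpha(yg),\qquad\alpha(Pg)=0,\label{rule1}\\
\lambda_{Xu}(\hat g)=\lambda_u(\xi\hat g),\qquad
\lambda_{Yu}(\hat g)=\lambda_u(\eta\hat g),\qquad
\lambda_u(\hat P\hat g)=0,\label{rule2}\\
\lambda_{\alpha(g)}(\hat h)=\ell(\hat h\hat g).\label{rule3}
\end{gather}
We use them only for products of degree at most $2L+2m-2\le D-2$.

\medskip
\noindent{\bf STEP (i)}: For $u\in V$, let
\[
b(u):=\lambda_u(P_2),\qquad c(u):=\lambda_u(P_1).
\]
Both lie in $\cP_{m-1}$. The map $b$ has rank at most $m$, because its values are polynomials in $y$ of degree less than $w$. The map $c$ has rank at most $m$, because $c(u)$ depends only on $\lambda_u(\xi^s)$ for $0\le s<m$. Define
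\begin{equation}\label{feedback}
X_1u:=Xu-\alpha(q\,b(u)),\qquad Y_1u:=Yu+\alpha(q\,c(u)).
\end{equation}
Then $\rank(X-X_1)\le m$ and $\rank(Y-Y_1)\le m$.

\begin{lemma}\label{closing}
We have $[X_1,Y_1]=[X,Y]$, and $\alpha(W)$ is invariant under $X_1$ and $Y_1$. If $X$ and $Y$ are invertible, then so are $X_1$ and $Y_1$.
\end{lemma}

\begin{proof}
Let $h\in\cP_{m-1}$. Since $\ell$ vanishes on multiples of $\hat q$, (\ref{rule3}) shows that $b$ and $c$ vanish on $\alpha(qh)$. Thus $X_1\alpha(qh)=\alpha(xqh)$ and $Y_1\alpha(qh)=\alpha(yqh)$. It follows that
\begin{align*}
X_1Y_1u&=XYu-\alpha(q\,b(Yu))+\alpha(xq\,c(u)),\\
Y_1X_1u&=YXu+\alpha(q\,c(Xu))-\alpha(yq\,b(u)).
\end{align*}
Applying $\lambda_u$ to (\ref{telescope}) and using (\ref{rule2}), we find that
\[
x\,c(u)-c(Xu)+y\,b(u)-b(Yu)=\lambda(u)P .
\]
Therefore $[X_1,Y_1]u=[X,Y]u+\lambda(u)\,\alpha(qP)=[X,Y]u$.

For $g\in W$, (\ref{rule1}) and (\ref{rule3}) give
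\[
X_1\alpha(g)=\alpha\big(xg-q\,\ell(P_2\hat g)\big),\qquad
Y_1\alpha(g)=\alpha\big(yg+q\,\ell(P_1\hat g)\big).
\]
Both vectors lie in $\alpha(W)$, by Lemma \ref{model}(b),(c) and (\ref{rule1}).

Finally, suppose $X$ and $Y$ are invertible, so that $\theta=xy$. For $h\in\cP_{m-1}$, put $u_h:=(yqh)(X,Y)v$. Then $b(u_h)=0$ by (\ref{moments}), so $X_1u_h=Xu_h=\alpha(qh)$. Now (\ref{feedback}) implies $\Ran X\subseteq\Ran X_1$, and $X_1$ is invertible. The same argument, with $(xqh)(X,Y)v$ and $c$ in place of $u_h$ and $b$, applies to $Y_1$.
\end{proof}

Let $\bar V:=V/\alpha(W)$, let $\pi:V\to\bar V$ be the quotient map, and let $\bar X,\bar Y$ be the operators induced by $X_1,Y_1$. By Lemma \ref{closing} and (\ref{feedback}), $\rank[\bar X,\bar Y]\le\rank[X,Y]$ and
\begin{equation}\label{pibound}
\rank(\bar X\pi-\pi X)\le m,\qquad\rank(\bar Y\pi-\pi Y)\le m .
\end{equation}

\medskip
\noindent{\bf STEP (ii)}: Identify $W$ with $T$, and let $X_T,Y_T$ be the commuting operators of multiplication by $x$ and $y$ on $T$. Define
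\[
\beta:V\to T,\qquad\beta(u):=\lambda_u(QP_2).
\]

\begin{lemma}\label{retract}
We have $\beta(\alpha(g))=g$ for $g\in W$, and
\[
\rank(X_T\beta-\beta X)\le m,\qquad\rank(Y_T\beta-\beta Y)\le m .
\]
\end{lemma}

\begin{proof}
The first assertion follows from (\ref{rule3}) and Lemma \ref{model}(a). By (\ref{telescope}),
\[
(x-\xi)QP_2=(q-\hat q)P_2,\qquad(y-\eta)QP_2=Q(P-\hat P)-(q-\hat q)P_1 .
\]
Apply $\lambda_u$, use (\ref{rule2}), and reduce modulo $(P,q)$. In $T$ we obtain
\[
X_T\beta(u)-\beta(Xu)=-\lambda_u(\hat qP_2),\qquad
Y_T\beta(u)-\beta(Yu)=\lambda_u(\hat qP_1).
\]
These two maps have rank at most $m$, for the same reasons as $b$ and $c$.
\end{proof}

By Lemma \ref{retract}, $(\beta,\pi):V\to T\oplus\bar V$ is an isomorphism. In particular, $\dim\bar V=\dim V-Lw\le\dim V-mj$. Under this isomorphism, $X$ and $Y$ differ from $X_T\oplus\bar X$ and $Y_T\oplus\bar Y$ by operators of rank at most $2m$ each, by Lemma \ref{retract} and (\ref{pibound}). If $X$ and $Y$ are invertible, then so are $X_T,Y_T$ (since $\theta$ is a unit in $T$) and $\bar X,\bar Y$ (by Lemma \ref{closing}). Hence the direct sum of $(X_T,Y_T)$ with any correction of $(\bar X,\bar Y)$ is a correction of $(X,Y)$, and $\Delta(X,Y)\le\Delta(\bar X,\bar Y)+4m$. This proves Theorem \ref{flat}. \qed

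\section{Proof of Theorem \ref{rest}}\label{PROOF2}

Throughout this section we assume the hypotheses of Theorem \ref{rest}. We show that every nonzero polynomial of degree at most $j$ has a small kernel on $R$, and we then use this to cover $R$ by square grids. We require two preliminary results. The first is a known sharpening of a lemma of Amitsur \cite{Am} on locally linearly dependent operators (see \cite{BS}, \cite{MS}); we include its short proof.

\begin{lemma}\label{amitsur}
Let $G,E,E'$ be finite-dimensional spaces, and let $(g,v)\mapsto gv$ be a bilinear map $G\times E\to E'$. Suppose that for each $v\in E$ there is a nonzero $g\in G$ with $gv=0$. Then for some nonzero $g\in G$ the map $v\mapsto gv$ has rank less than $\dim G$.
\end{lemma}

\begin{proof}
If $\F$ is finite, then $E$ cannot be covered by fewer than $|G|$ subspaces each having at most $|E|/|G|$ elements, and the assertion follows. If $\F$ is infinite, choose $v$ with $s:=\dim Gv$ maximal, so that $s<\dim G$. Let $g_1v,\ldots,g_sv$ be a basis of $Gv$, and choose $g\ne0$ with $gv=0$. Suppose $gv'\notin Gv$ for some $v'$. The vectors $gv',g_1(v+tv'),\ldots,g_s(v+tv')$ are independent for $t=0$, and hence for some $t\ne0$. For such $t$ they all lie in $G(v+tv')$, a contradiction. Thus $gE\subseteq Gv$.
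\end{proof}

For $0\ne g\in\cP$, let $g^+$ denote the homogeneous part of $g$ of highest degree.

\begin{lemma}\label{leading}
Let $h_0,p\in\cP$ be coprime, with $\deg h_0\le6j$ and $\deg p=w\ge1$, and let $M:=7jw$. There are $a,b\in\cP$ such that $ah_0,\,bp\in\cP_{3M}$, the polynomial $h:=ah_0+bp$ has degree $2M$, and $h^+$ is coprime to $p^+$.
\end{lemma}

\begin{proof}
Let $k:=\deg h_0$, so that $k+w\le M$ and $kw\le M$. The map $(a,b)\mapsto ah_0+bp$ from $\cP_{M-k}\oplus\cP_{M-w}$ to $\cP_M$ has kernel isomorphic to $\cP_{M-k-w}$. Its image therefore has codimension $kw$, so it contains nonzero polynomials $h_1\in\F[x]$ and $h_2\in\F[y]$. Every monomial of degree $2M$ is divisible by $h_1^+$ or by $h_2^+$. Hence every nonzero form of degree $2M$ equals $(f_1h_1+f_2h_2)^+$ for suitable forms $f_1,f_2$ of degree at most $2M$. It remains to exhibit a form of degree $2M$ coprime to $p^+$. With $f(x):=p^+(x,1)$, the homogenization of $1+x^{2M-\deg f}f$ is such a form.
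\end{proof}

\begin{lemma}\label{kernel}
Let $\mu:=2402\,n/j$. For every nonzero $g\in\cP_j$,
\[
\dim\big(R\cap\ker g(X,Y)\big)\le\mu\deg g .
\]
\end{lemma}

\begin{proof}
We first consider an irreducible polynomial $p$ of degree $w\le j$. Set
\[
N:=p(X,Y),\qquad S:=\lfloor j/w\rfloor,\qquad
Z_s:=R\cap\ker N\cap\Ran N^s\quad(0\le s\le S),
\]
and
\[
e:=r\binom{23jw+2}2\le300\,rj^2w^2 .
\]
By Lemma \ref{reorder}, reordering an expression of degree at most $23jw$ in $X,Y$ changes it by an operator of rank at most $e$. Every reordering below stays within this degree. We claim that
\begin{equation}\label{step}
\dim Z_{s-1}-\dim Z_s\le8e\qquad(1\le s\le S).
\end{equation}

Fix $s$ and let $P:=p^s$. By Lemma \ref{reorder}, the vectors satisfying (\ref{Pv1}) form the space $E:=K_D\cap\ker N^s$, and $\Ran P(X,Y)+R_D=\Ran N^s+R_D$. By hypothesis, (\ref{Pv2}) fails for every $v\in E$. We may therefore apply Lemma \ref{amitsur}, taking for $G$ a complement of $\cP_D\cap P\cP$ in $\cP_D$, and $E':=V/(\Ran N^s+R_D)$. Each of $\dim G$, $\dim R_D$ and $\codim K_D$ is at most $e$. We thus obtain $g_0\in\cP_D$, not divisible by $p^s$, such that
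\begin{equation}\label{g0}
g_0(X,Y):\ker N^s\longrightarrow V/\Ran N^s\quad\text{has rank at most }3e .
\end{equation}

Write $g_0=p^ih_0$, where $i<s$ and $p\nmid h_0$. Let $h=ah_0+bp$ be as in Lemma \ref{leading}, and put $H:=h(X,Y)$. With $a_1:=ap^{s-1-i}$ we have $hp^{s-1}=a_1g_0+p^sb$. Consequently each of the operators
\[
HN^{s-1}-a_1(X,Y)g_0(X,Y)-N^sb(X,Y)\qquad\text{and}\qquad[a_1(X,Y),N^s]
\]
has rank at most $e$. Together with (\ref{g0}), this shows that $HN^{s-1}:\ker N^s\to V/\Ran N^s$ has rank at most $5e$. Now $Z_{s-1}\subseteq N^{s-1}(\ker N^s)$, $HR\subseteq R$, and $\rank[H,N]\le e$. It follows that
\begin{equation}\label{Zprime}
Z':=\{u\in Z_{s-1}:Hu\in Z_s\}\quad\text{has codimension at most $6e$ in $Z_{s-1}$.}
\end{equation}

We next bound $\dim Z'$ from above, using the fact that $R$ is generated by $\Ran\Gamma$. Let $R':=N^SR$. Suppose $f=h^+f_1+(p^+)^Sf_2$, where both terms are forms of degree $k$. For $u\in\Ran\Gamma$, Lemma \ref{reorder} gives
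\[
f(X,Y)u\equiv Hf_1(X,Y)u+N^Sf_2(X,Y)u\pmod{R_{k-1}} .
\]
By induction on $k$, the space $R/(HR+R')$ is therefore spanned by the vectors $f(X,Y)u$, where $u\in\Ran\Gamma$ and $f$ runs through a monomial basis of $\cP/(h^+,(p^+)^S)$. These two forms are coprime, so the basis has $(\deg h)\,Sw\le14j^2w$ elements. Hence $\dim R/(HR+R')\le e$.

Let $U:=\{u\in R:Hu\in R'\}$. Rank--nullity for $H:R\to R/R'$ now gives $\dim U\le\dim R'+e$. Since $\rank[H,N^S]\le e$, the space $U\cap R'$ has codimension at most $e$ in $R'$, and so codimension at most $2e$ in $U$. In particular,
\[
\dim(U\cap\ker N)\le\dim(R'\cap\ker N)+2e .
\]
Observe that $R'\cap\ker N\subseteq Z_s$, and that the map $Z'\to Z_s/(R'\cap\ker N)$ induced by $H$ has its kernel inside $U\cap\ker N$. Thus $\dim Z'\le\dim Z_s+2e$. With (\ref{Zprime}), this proves (\ref{step}).

The dimension of $\ker N\cap\Ran N^S$ is the number of nilpotent Jordan blocks of $N$ of size greater than $S$. So $\dim Z_S\le n/(S+1)\le wn/j$. Summing (\ref{step}) and using $rj^4\le n$, we get
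\begin{equation}\label{irred}
\dim(R\cap\ker N)=\dim Z_0\le wn/j+2400\,rj^3w\le2401\,wn/j .
\end{equation}

Finally, let $g$ have degree $k\le j$. The case $k=0$ is trivial. Otherwise write $g=p_1\cdots p_t$ with each $p_i$ irreducible. By Lemma \ref{reorder}, $g(X,Y)$ differs from $p_1(X,Y)\cdots p_t(X,Y)$ by an operator of rank at most $r\binom k2\le kn/j$. The nullity of a product of operators on $R$ is at most the sum of their nullities, so the result follows from (\ref{irred}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rest}]
By a \emph{grid of side $t$} we mean a family of functionals on $R$ of the form
\[
\lambda X^aY^b|_R\qquad(0\le a,b<t),
\]
where $\lambda\in V^*$. Let $t_0$ be the largest power of $2$ with $2t_0-2\le j$; then $j/4<t_0\le j$. For $t=t_0,t_0/2,\ldots,1$ in turn, we select grids of side $t$ for as long as this can be done while keeping all of the selected functionals linearly independent. Let $U_t\subseteq R^*$ be the span of the functionals selected up to the end of stage $t$, and let $u_t$ be its codimension.

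At the end of stage $t$, every grid of side $t$ is dependent modulo $U_t$. By Lemma \ref{amitsur}, there is a nonzero polynomial $g$, of degree less than $t$ in each variable, such that the map $\lambda\mapsto\lambda\,g(X,Y)$ from $R^*$ to $R^*/U_t$ has rank less than $t^2$. Thus $g(X,Y)|_R$ has rank at most $\dim U_t+t^2-1$. Since $\deg g\le2t-2\le j$, Lemma \ref{kernel} yields
\[
u_t\le2(t-1)\mu+t^2-1 .
\]
In particular $u_1=0$, so the selected functionals form a basis of $R^*$.

Denote the generators of the selected grids by $\lambda_i$, and their sides by $s_i$. There are at most $n/t_0^2$ grids of side $t_0$, and at most $u_{2t}/t^2$ grids of each side $t<t_0$. Hence
\begin{equation}\label{perimeter}
\sum_is_i\le\frac n{t_0}+\sum_{t<t_0}(4\mu+4t)\le\frac{4n}j+4\mu\log_2j+4j ,
\end{equation}
where the middle sum is over powers of $2$.

Let $V_0$ be the space of arrays $z=(z_{i,a,b})$, where $0\le a,b<s_i$. On $V_0$ define commuting invertible operators by
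\[
(X_0z)_{i,a,b}:=z_{i,a+1,b},\qquad(Y_0z)_{i,a,b}:=z_{i,a,b+1},
\]
with $a+1$ and $b+1$ taken modulo $s_i$. Define $\Phi:V\to V_0$ by $(\Phi u)_{i,a,b}:=\lambda_i(X^aY^bu)$. Since $\Phi|_R$ is an isomorphism, the map $u\mapsto(\Phi u,u+R)$ is an isomorphism of $V$ onto $V_0\oplus V/R$.

The coordinate $(i,a,b)$ of $(\Phi Y-Y_0\Phi)u$ vanishes unless $b=s_i-1$. For $a<s_i-1$, the coordinate $(i,a,b)$ of $(\Phi X-X_0\Phi)u$ equals $\lambda_i(X^a[Y^b,X]u)$. This vanishes whenever $u\in\bigcap_{k<t_0}\ker(\Gamma Y^k)$, a subspace of codimension at most $rt_0$. Therefore
\[
\rank(\Phi Y-Y_0\Phi)\le\sum_is_i,\qquad\rank(\Phi X-X_0\Phi)\le\sum_is_i+rt_0 .
\]
The operators induced by $X,Y$ on $V/R$ commute, and they are invertible if $X$ and $Y$ are. Their direct sum with $(X_0,Y_0)$, transported to $V$, is thus a correction of $(X,Y)$, and
\[
\Delta(X,Y)\le2\sum_is_i+rt_0 .
\]
Since $j\le n/j$ and $rt_0\le rj\le n/j$, the theorem follows from (\ref{perimeter}).
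\end{proof}

\begin{thebibliography}{LKMV}

\bibitem[Am]{Am} S.~A. Amitsur, Generalized polynomial identities and pivotal monomials, \emph{Trans. Amer. Math. Soc.} 114 (1965).

\bibitem[AP]{AP} G. Arzhantseva and L. P\u aunescu, Almost commuting permutations are near commuting permutations, \emph{J. Funct. Anal.} 269 (2015).

\bibitem[BBG]{BBG} T. Bauer, G. Blachar and B. Greenfeld, Rank-stability of polynomial equations, arXiv preprint (2024).

\bibitem[BM]{BM} O. Becker and J. Mosheiff, Abelian groups are polynomially stable, \emph{Int. Math. Res. Not.} (2021).

\bibitem[BY]{BY} J. Bourgain and A. Yehudayoff, Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders, \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem[BS]{BS} M. Bre\v sar and P. \v Semrl, On locally linearly dependent operators and derivations, \emph{Trans. Amer. Math. Soc.} 351 (1999).

\bibitem[Ch]{Ch} M.-D. Choi, Almost commuting matrices need not be nearly commuting, \emph{Proc. Amer. Math. Soc.} 102 (1988).

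\bibitem[CF]{CF} R.~E. Curto and L. Fialkow, Recursively determined representing measures for bivariate truncated moment sequences, \emph{J. Operator Theory} 70 (2013).

\bibitem[Da]{Da} K.~R. Davidson, Almost commuting Hermitian matrices, \emph{Math. Scand.} 56 (1985).

\bibitem[DS]{DS} Z. Dvir and A. Shpilka, Towards dimension expanders over finite fields, \emph{Combinatorica} 31 (2011).

\bibitem[DW]{DW} Z. Dvir and A. Wigderson, Monotone expanders: constructions and applications, \emph{Theory Comput.} 6 (2010).

\bibitem[EG]{EG} G. Elek and \L. Grabowski, Almost commuting matrices with respect to the rank metric, \emph{Groups Geom. Dyn.} 15 (2021).

\bibitem[GP]{GP} I.~M. Gelfand and V.~A. Ponomarev, Remarks on the classification of a pair of commuting linear transformations in a finite-dimensional space, \emph{Funct. Anal. Appl.} 3 (1969).

\bibitem[GR]{GR} L. Glebsky and L.~M. Rivera, On low rank perturbations of complex matrices and some discrete metric spaces, \emph{Electron. J. Linear Algebra} 18 (2009).

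\bibitem[Io]{Io} A. Ioana, Stability for product groups and property $(\tau)$, \emph{J. Funct. Anal.} 279 (2020).

\bibitem[Lin]{Lin} H. Lin, Almost commuting selfadjoint matrices and applications, \emph{Fields Inst. Commun.} 13 (1997).

\bibitem[LKMV]{LKMV} M.~S. Liv\v sic, N. Kravitsky, A.~S. Markus and V. Vinnikov, \emph{Theory of Commuting Nonselfadjoint Operators}, Kluwer, 1995.

\bibitem[MS]{MS} R. Meshulam and P. \v Semrl, Locally linearly dependent operators, \emph{Pacific J. Math.} 203 (2002).

\end{thebibliography}

\end{document}
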